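\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ev}[1]{\langle\langle #1\rangle\rangle}
\DeclareMathOperator{\tr}{Tr}

\title{Growth rates of classical spin networks:\\ the volume conjecture up to one unit of spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
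\maketitle

\begin{abstract}
The volume conjecture for classical spin networks predicts that the evaluation of a bridgeless trivalent graph with all spins equal to $k$ grows like $3^{k\#E}$. We prove this growth for every bridgeless graph when each spin may be $k$ or $k+1$. With all spins exactly $k$, we prove it for almost every holonomy. More generally, with the same tolerance of one unit of spin, we determine the exponential growth rate of every coloring satisfying the strict triangle inequalities. The rate is maximal exactly when the network has a Euclidean configuration, which may be flexible or singular.
\end{abstract}

\section{Introduction}

A classical spin network consists of a trivalent graph $\Gamma$, with edge set $E$, and an admissible coloring $c:E\to\N$. An edge of color $c_e$ carries the representation of $\SU_2$ of spin $c_e/2$, and contracting one invariant tensor per vertex produces a number. We use two normalizations of it, recalled in Section \ref{sec:int}. The standard evaluation $\ev{\Gamma,c}$ is an integer. The unitary evaluation $U(\Gamma,c)$ is the $6j$-symbol when $\Gamma$ is the tetrahedron. The two differ by explicit factorials.

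Ponzano and Regge \cite{PR} predicted, and Roberts \cite{Ro} proved, that the $6j$-symbol with colors $kc$ oscillates with polynomially small amplitude when $c$ lists the edge lengths of a non-degenerate Euclidean tetrahedron. For general graphs, Garoufalidis and van der Veen \cite{GV} showed that an asymptotic expansion exists, without identifying its growth rates. Costantino and March\'e \cite{CM} computed the leading term of $|U(\Gamma,kc)|^2$ under three non-degeneracy hypotheses; see also \cite{DGH}. These hypotheses are hard to check, and they already fail for the uniformly colored cube.

The central problem about the exponential rate is the following analogue of the volume conjecture for knots. It was posed in the first version of \cite{GV} and put in this form by Abdesselam \cite[Conjecture 1]{Ab}.

\begin{conjecture*}[Volume conjecture for classical spin networks]
If $\Gamma$ has no bridge, then $\limsup_{k}|\ev{\Gamma,2k}|^{1/k}=3^{\#E}$.
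\end{conjecture*}

Abdesselam proved the upper bound for all graphs, and the equality for prisms. A general lower bound meets two obstacles. One must produce a Euclidean configuration for an arbitrary graph. One must then rule out cancellation, although the space of configurations may be singular and of positive dimension.

\subsection{Two consecutive spins}

Our main result is the conjectured growth for all graphs, with spins allowed to differ by one.

\begin{theorem}\label{thm:main}
For every connected bridgeless trivalent graph $\Gamma$ there is a constant $C$ such that, for all large $k$,
$$k^{-C}\,3^{k\#E}\ \le\ \max_{c:E\to\{2k,\,2k+2\}}|\ev{\Gamma,c}|\ \le\ k^{C}\,3^{k\#E}.$$
In particular, there is a fixed set $B\subset E$ such that the networks with spin $k+1$ on $B$ and spin $k$ elsewhere have exponential growth rate $3^{\#E}$.
\end{theorem}

If $\Gamma$ has a bridge, all these evaluations vanish for $k\ge1$. We do not prove that $B$ can be taken empty, so the literal form of the conjecture is not settled here.

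\subsection{The growth rate of an arbitrary coloring}

A \emph{Euclidean configuration} of $(\Gamma,c)$ assigns a unit vector $P_h\in\R^3$ to each half-edge, so that the two halves of an edge get opposite vectors and $\sum c_hP_h=0$ at each vertex. For planar $\Gamma$, this is a possibly self-intersecting polyhedron dual to $\Gamma$ with edge lengths $c$. A \emph{complex configuration} is defined in the same way, with $P_h\in\C^3$ and $P_h\cdot P_h=1$. It has complex dihedral angles $\theta_e$, defined modulo $\pi$, and a Regge action $S=\frac12\sum_ec_e\theta_e$ whose imaginary part is well defined.

In Section \ref{sec:int} we attach to $(\Gamma,c)$ an explicit regular function $f$ on a product $X$ of copies of $\PSL_2(\C)$. With $n=\dim_\C X$, set
\begin{equation}\label{eq:rho}
\rho=\inf\Big\{\max_\gamma|f|\ :\ \gamma\text{ is an $n$-cycle which is non-zero in }H_n(X;\Q)\Big\}.
\end{equation}

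\begin{theorem}\label{thm:rate}
Let $\Gamma$ be connected and bridgeless, and let $c$ be an admissible coloring satisfying the strict triangle inequalities. Put
$$m_k=\max_{b\in\{0,2\}^E}|U(\Gamma,kc-b)|.$$
\begin{enumerate}
\item For every $b\in\Z^E$ there is $C$ such that $|U(\Gamma,kc+b)|\le k^Cm_k$ for large $k$.
\item The sequence $m_k^{1/k}$ converges to $\rho\le1$. If $\rho>0$, then $m_k=k^{O(1)}\rho^k$.
\item One has $\rho=1$ if and only if $(\Gamma,c)$ has a Euclidean configuration.
\item Suppose that $c$ lies outside the finitely many hyperplanes defined in Subsection \ref{sub:complex}, and that $\rho>0$. Then $\rho=e^{-|\mathrm{Im}\,S|}$, where $S$ is the Regge action of a complex configuration.
\end{enumerate}
\end{theorem}

The key point is item 1. Evaluations are periods of a rank one connection on a space of points of $\P^1$. We show that its top cohomology is spanned by logarithmic forms attached to ear decompositions. Ears share no edges, and for this reason each such form changes each spin by at most one.

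\subsection{Networks with holonomies}

As in \cite{CM}, one may insert an element of $\SU_2$ along each edge. Such a holonomy $\psi$ twists both the evaluation and the gluing condition for configurations.

\begin{theorem}\label{thm:hol}
Let $\Gamma$ be connected and bridgeless. For all $\psi$ in an open subset of full measure of $\SU_2^E$,
$$\limsup_k|\ev{\Gamma,2k,\psi}|^{1/k}=3^{\#E}.$$
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:hol} both use the fact that the uniform coloring has a Euclidean configuration for every holonomy (Proposition \ref{prop:exist}). For the trivial holonomy, this is the existence of a unit vector flow in $\R^3$, conjectured by Jain \cite{Ja}; see \cite{HMM} for background. By Theorem \ref{thm:rate}, any proof of the volume conjecture must establish it. We derive the statement we need from Lagrangian Floer theory, building on work of Smith \cite{Sm}.

\subsection{Some questions}

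\begin{itemize}
\item[-] Can $B$ always be taken empty in Theorem \ref{thm:main}? This is exactly what remains of the conjecture.
\item[-] Is there a geometric rule selecting the complex configuration in item 4 of Theorem \ref{thm:rate}?
\item[-] Does item 1 have an analogue for quantum spin networks?
\end{itemize}

\section{Spin network evaluations as integrals}\label{sec:int}

Throughout, $\Gamma$ is connected and bridgeless. It may have multiple edges, but it has no loops. Write $V$ and $H$ for the sets of vertices and half-edges, with $\#V=2N$ and $\#E=3N$. A half-edge $h$ has a vertex $v(h)$ and an opposite half $\bar h$. We orient each edge and write $e=(h,\bar h)$. An \emph{angle} $\alpha$ is a pair of half-edges at the same vertex.

Let $d$ be a coloring. At a vertex $v$ with colors $d_1,d_2,d_3$, put $s_v=(d_1+d_2+d_3)/2$, and give the angle $\{1,2\}$ the color $d_{12}=s_v-d_3$. The coloring is \emph{admissible} if every $d_\alpha$ lies in $\N$. The triangle inequalities are strict if every $d_\alpha$ is positive.

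\subsection{Normalizations}

Let $G=\SU_2$, and write $[x,y]=\det(x,y)$ for $x,y\in\C^2$. We identify $\R^3$ with the traceless Hermitian matrices, so that a unit vector $x\in\C^2$ defines $P(x)=2xx^*-1\in S^2$. For unit vectors $x,y$,
\begin{equation}\label{eq:bracket}
|[x,y]|^2=1-\tfrac14|P(x)+P(y)|^2 .
\end{equation}
The space $V_d\subset(\C^2)^{\otimes d}$ of symmetric tensors carries the induced Hermitian product and the invariant bilinear form $\omega_d(x^d,y^d)=[x,y]^d$.

A \emph{holonomy} is a family $\psi_h\in G$ with $\psi_{\bar h}=\psi_h^{-1}$. For admissible $d$, let $\iota_v$ be a unit invariant vector in $\bigotimes_{v(h)=v}V_{d_h}$. We define $U(\Gamma,d,\psi)$, up to a phase, by contracting $\bigotimes_v\iota_v$ with the forms $\omega_{d_e}(\cdot,\psi_h\,\cdot)$. We set it to zero if $d$ is not admissible, and we omit $\psi$ when it is trivial. The standard evaluation of \cite{GV,CM} satisfies
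\begin{equation}\label{eq:norm}
|\ev{\Gamma,d,\psi}|^2=|U(\Gamma,d,\psi)|^2\ \frac{\prod_v(s_v+1)!}{\prod_\alpha d_\alpha!}.
\end{equation}
When $d-2k$ is bounded, the fraction is $k^{O(1)}3^{2k\#E}$.

Averaging over $G$ at a vertex is the orthogonal projection onto the invariants. Hence, for any vectors $\xi_h\in V_{d_h}$,
\begin{equation}\label{eq:avg}
\int_{G^V}\prod_{e=(h,\bar h)}\omega_{d_e}\big(g_{v(h)}\xi_h,\ \psi_hg_{v(\bar h)}\xi_{\bar h}\big)\,dg
=U(\Gamma,d,\psi)\prod_v\Big\langle\iota_v,\bigotimes_{v(h)=v}\xi_h\Big\rangle ,
\end{equation}
and the integral vanishes if $d$ is not admissible.

\subsection{Coherent states}

Fix an admissible coloring $c$ with strict triangle inequalities. We apply \eqref{eq:avg} to coherent states, as in \cite{LS,DGH}. Choose unit vectors $u_h\in\C^2$ with $\sum_{v(h)=v}c_hP(u_h)=0$ at each vertex. The three lines $\C u_h$ at a vertex are distinct. For $g\in\mathrm{SL}_2(\C)^V$ put
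$$x_h=g_{v(h)}u_h,\qquad \ell_e=[x_h,\psi_hx_{\bar h}],\qquad f_\psi=\prod_e\ell_e^{c_e}.$$

\begin{lemma}\label{lem:coh}
For each $b\in\Z^E$ there is $\kappa>0$ such that
$$\Big|\int_{G^V}\prod_e\ell_e^{kc_e+b_e}\,dg\Big|=(\kappa+o(1))\,k^{-3N/2}\,|U(\Gamma,kc+b,\psi)|.$$
\end{lemma}

\begin{proof}
If $b$ has odd sum at some vertex, both sides vanish. Otherwise take $d=kc+b$ and $\xi_h=u_h^{d_h}$ in \eqref{eq:avg}. The invariant linear form
$x_1^{d_1}\otimes x_2^{d_2}\otimes x_3^{d_3}\mapsto\prod_{i<j}[x_i,x_j]^{d_{ij}}$
has squared norm given by the theta evaluation \cite[Lemma 4.1]{CM}. Therefore
$$|\langle\iota_v,u_1^{d_1}\otimes u_2^{d_2}\otimes u_3^{d_3}\rangle|^2
=\frac{d_1!\,d_2!\,d_3!}{(s_v+1)!\,d_{12}!\,d_{13}!\,d_{23}!}\prod_{i<j}|[u_i,u_j]|^{2d_{ij}}.$$
The law of cosines gives $|[u_i,u_j]|^2=(c_1+c_2+c_3)c_{ij}/(2c_ic_j)$. In Stirling's formula the exponential factors then cancel, and the right-hand side is asymptotic to a positive multiple of $k^{-3/2}$.
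\end{proof}

A Euclidean configuration of $(\Gamma,c,\psi)$ is a map $P:H\to S^2$ with $P_h+\psi_h\cdot P_{\bar h}=0$ for all $h$ and $\sum_{v(h)=v}c_hP_h=0$ for all $v$.

\begin{lemma}\label{lem:crit}
On $G^V$ one has $|f_\psi|\le1$. The map $g\mapsto(P(x_h))_h$ is a bijection from the points of $\SO_3^V$ where $|f_\psi|=1$ to the Euclidean configurations. All these points are critical for $f_\psi$.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:bracket}, because $\SO_3$ acts simply transitively on the triples of side vectors of a given non-degenerate triangle.

Suppose that $f_\psi(g)\ne0$. Let $\Pi_h$ be the linear involution of $\C^2$ which fixes $x_h$ and reverses $\psi_hx_{\bar h}$. The derivative of $\log f_\psi$ along $g_v\mapsto e^{t\xi}g_v$ is
\begin{equation}\label{eq:dlog}
\sum_{v(h)=v}c_h\frac{[\xi x_h,\psi_hx_{\bar h}]}{[x_h,\psi_hx_{\bar h}]}=\frac12\sum_{v(h)=v}c_h\tr(\xi\,\Pi_h).
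\end{equation}
If $g\in G^V$ and $|f_\psi(g)|=1$, then $\psi_hx_{\bar h}$ is orthogonal to $x_h$. So $\Pi_h=P(x_h)$, and \eqref{eq:dlog} vanishes.
\end{proof}

Until Section \ref{sec:exist} the holonomy is trivial. Then $\ell_e=[u_h,g_eu_{\bar h}]$ with $g_e=g_{v(h)}^{-1}g_{v(\bar h)}$, so we may fix a vertex $v_0$ and impose $g_{v_0}=1$ in all integrals. Put
$$X=\PSL_2(\C)^{V\setminus v_0},\qquad K=\SO_3^{V\setminus v_0},\qquad n=6N-3.$$
By admissibility, $f=\prod_e\ell_e^{c_e}$ is even in each $g_v$, so it is a regular function on $X$. This is the function in \eqref{eq:rho}. The class of $K$ spans $H_n(X;\Q)$. We let $\mu$ be the invariant holomorphic $n$-form with $\int_K\mu=1$.

\section{Reduction to two consecutive spins via logarithmic forms}\label{sec:ears}

In Subsection \ref{sub:ears} we describe the logarithmic forms on a configuration space attached to a graph. In Subsection \ref{sub:periods} we express their periods as spin networks, and in Subsection \ref{sub:reduction} we reduce all other periods to these.

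\subsection{Ear forms}\label{sub:ears}

Let $\G$ be a connected simple graph containing a triangle $\Delta$, and fix three distinct points $z_i\in\P^1$ for $i\in\Delta$. Let $Y(\G)$ be the variety of all ways of assigning points $z_i\in\P^1$ to the other vertices so that adjacent vertices get distinct points. A regular form of top degree on $Y(\G)$ is \emph{logarithmic} if it has at most simple poles along the boundary of a smooth compactification with normal crossings. This does not depend on the compactification.

\begin{definition}[Ear systems]
An \emph{ear system} is a sequence of paths in $\G$, each with at least one interior vertex, such that:
\begin{itemize}
\item[-] the interiors of the paths partition the vertices outside $\Delta$;
\item[-] the two ends of each path are distinct, and each end lies in $\Delta$ or in the interior of an earlier path.
\end{itemize}
Lift $z_i$ to $x_i\in\C^2$. The \emph{ear form} of the system is the exterior product, over its paths $(i_0,i_1,\dots,i_{r+1})$, of the forms
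$$\frac{[x_{i_0},x_{i_{r+1}}]}{[x_{i_0},x_{i_1}][x_{i_1},x_{i_2}]\cdots[x_{i_r},x_{i_{r+1}}]}\ \bigwedge_{t=1}^r[x_{i_t},dx_{i_t}].$$
\end{definition}

These are variants of the Parke--Taylor forms on $\mathcal M_{0,m}$; see \cite{BD}. An ear form does not depend on the lifts and is regular on $Y(\G)$. It is also logarithmic. Indeed, choose an affine coordinate in which the three fixed points are finite. Modulo differentials of earlier coordinates,
$$d\log\frac{z_{i_t}-z_{i_{t-1}}}{z_{i_t}-z_{i_{r+1}}}\equiv
\frac{(z_{i_{t-1}}-z_{i_{r+1}})\,dz_{i_t}}{(z_{i_t}-z_{i_{t-1}})(z_{i_t}-z_{i_{r+1}})}.$$
The product of these forms, over all $t$ and all paths, telescopes to the ear form up to sign.

The paths of an ear system are \emph{edge-disjoint}: each edge of a path contains an interior vertex of that path, and this vertex lies on no earlier path.

\begin{proposition}\label{prop:ears}
The mixed Hodge structure on $H^j(Y(\G))$ is pure of type $(j,j)$ for every $j$. The ear forms span the logarithmic forms of top degree on $Y(\G)$.
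\end{proposition}

Deletion and contraction were applied to such spaces in \cite{EH}, and the purity statement is close to the main result of \cite{CCR}.

\begin{proof}
We use induction on the number of edges. Suppose first that every edge outside $\Delta$ is a bridge. Then $\G$ is $\Delta$ with trees attached, so $Y(\G)$ is an iterated $\C$-bundle over a point and is contractible. If $\G=\Delta$, the empty system gives the constant $1$. Otherwise there is no non-zero logarithmic form of top degree, since logarithmic forms inject into cohomology \cite{D2}.

Now let $e=ab$ be an edge outside $\Delta$ which is not a bridge. Then $Y(\G)$ is the complement in $Y(\G-e)$ of the smooth divisor $\{z_a=z_b\}=Y(\G/e)$, where parallel edges of $\G/e$ are merged. Purity follows from the Gysin sequence
$$H^j(Y(\G-e))\to H^j(Y(\G))\to H^{j-1}(Y(\G/e))(-1).$$

The residue along $Y(\G/e)$ of a logarithmic form on $Y(\G)$ is logarithmic. If it vanishes, the form is logarithmic on $Y(\G-e)$. It is then a combination of ear forms of $\G-e$, which are also ear forms of $\G$. So it suffices to show that each ear form of $\G/e$ is, up to sign, the residue of an ear form of $\G$.

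Take an ear system of $\G/e$ and let $o$ be the contracted vertex. Lift each edge at $o$ to an edge of $\G$ at $a$ or at $b$.

{\bf First case:} $o$ is interior to a path, and the two edges of this path at $o$ lift at different ends of $e$. Insert $e$ in this path and lift the other paths. The result is an ear system of $\G$.

{\bf Second case:} otherwise we can name the ends of $e$ so that either $a\in\Delta$, or both edges of the path through $o$ lift at $a$. Let $a$ take the place of $o$ there. Each path with an end at $o$ lifts to a path with an end at $a$ or at $b$. If some of them end at $b$, prolong the first one by the edge $e$, so that $b$ becomes interior to it. If none does, append the path $(a,b,w)$ to the system, where $w\ne a$ is a neighbor of $b$. Such a neighbor exists because $e$ is not a bridge. Again we get an ear system of $\G$.

In all cases $[x_a,x_b]$ occurs once in the denominator of the new form and does not occur in its numerator. Taking the residue removes this factor together with the differential of $z_b$, and sets $z_a=z_b$ elsewhere. This gives the original ear form up to sign.
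\end{proof}

\subsection{Periods of ear forms}\label{sub:periods}

Let $\Gamma'$ be the graph with vertex set $H$ whose edges are the edges and the angles of $\Gamma$. It is obtained by replacing each vertex of $\Gamma$ by a triangle. Let $\Delta$ be the triangle at $v_0$. Since $\PSL_2(\C)$ acts simply transitively on triples of distinct points of $\P^1$, the map $g\mapsto(\C x_h)_h$ identifies
$$Y=X\setminus\{f=0\}$$
with $Y(\Gamma')$. In particular this variety is affine. If $\eta$ is a regular form on $Y$, then $f^k\eta$ is regular on $X$ for large $k$.

\begin{lemma}\label{lem:period}
For every ear form $\Omega$ of $\Gamma'$ there is $C$ such that $|\int_Kf^k\Omega|\le Cm_k$ for $k\ge2$.
\end{lemma}

\begin{proof}
Use the lifts $x_h=g_{v(h)}u_h$. The bracket of an angle is then a non-zero constant, and $\bigwedge_{v(h)=v}[x_h,dx_h]$ is a non-zero invariant $3$-form in $g_v$. Let $a_j,b_j$ be the ends of the $j$-th path, and let $F\subset E$ be the set of edges of $\Gamma$ used by the paths. Up to a constant,
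$$\Omega=\frac{\prod_j[x_{a_j},x_{b_j}]}{\prod_{e\in F}\ell_e}\ \mu .$$

We have $[x_a,x_b]=[u_a,g_{v(a)}^{-1}g_{v(b)}u_b]$. The matrix $g_{v(a_j)}^{-1}g_{v(b_j)}$ is the product of the $g_e^{\pm1}$ along the $j$-th path, and inversion in $\mathrm{SL}_2$ is linear in the entries. As the paths are edge-disjoint, the numerator is linear in each $g_e$ with $e\in F$. Therefore $f^k\Omega/\mu$ is a linear combination, with coefficients independent of $k$, of products
$$\prod_{e\notin F}\ell_e^{kc_e}\ \prod_{e\in F}\ell_e^{kc_e-1}[\xi_e,g_e\xi'_e],$$
where $\xi_e,\xi'_e$ are basis vectors of $\C^2$.

Put $d=kc_e$. The function $\ell_e^{d-1}[\xi_e,g_e\xi'_e]$ is a matrix coefficient between unit vectors of the unitary representation $V_{d-1}\otimes V_1\simeq V_d\oplus V_{d-2}$. So it can be written as
$$\omega_d(\zeta_1,g_e\zeta_2)+\omega_{d-2}(\zeta_3,g_e\zeta_4),\qquad|\zeta_i|\le1.$$
Expand the product over $F$ and apply \eqref{eq:avg}. Each of the resulting integrals is bounded by $|U(\Gamma,kc-b)|$ for some $b\in\{0,2\}^E$.
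\end{proof}

\subsection{Reduction of arbitrary periods}\label{sub:reduction}

The next argument is that of Esnault, Schechtman and Viehweg for hyperplane arrangements \cite{ESV}, with Proposition \ref{prop:ears} in place of Brieskorn's theorem.

\begin{proposition}\label{prop:reduction}
For every regular function $p$ on $Y$ there is $C$ such that $|\int_Kpf^k\mu|\le k^Cm_k$ for large $k$.
\end{proposition}

\begin{proof}
Let $\bar Y$ be a smooth projective compactification of $Y$ whose boundary $D$ has simple normal crossings. By \cite{D2}, $H^j(\bar Y,\Omega^i(\log D))$ is the $i$-th graded piece of the Hodge filtration of $H^{i+j}(Y)$. By Proposition \ref{prop:ears} it vanishes for $j>0$.

Extend scalars to the field $\C(s)$ and consider the connection $\nabla=d+s\,d\log f$. Its residues along $D$ lie in $s\Z$, so none of them is a positive integer. Under this condition the inclusion
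$$(\Omega^\bullet(\log D),\nabla)\subset(\Omega^\bullet(*D),\nabla)$$
is a quasi-isomorphism; see \cite[II.3]{D1} or \cite[\S2]{EV}. Zero residues are allowed here, which is why no genericity of $c$ is needed.

The hypercohomology of both complexes is computed by global sections: on the left by the vanishing above, and on the right because $Y$ is affine. So every regular $n$-form on $Y$ is $\nabla$-cohomologous to a logarithmic one. By Proposition \ref{prop:ears},
$$p\mu=\sum_ir_i(s)\,\Omega_i+\nabla\eta,$$
with ear forms $\Omega_i$, rational functions $r_i$, and $\eta\in\Omega^{n-1}(Y)\otimes\C(s)$.

Set $s=k$, a large integer, and multiply by $f^k$. The last term becomes $d(f^k\eta)$, and $f^k\eta$ is regular on $X$. So its integral over $K$ is zero, and Lemma \ref{lem:period} concludes.
\end{proof}

Item 1 of Theorem \ref{thm:rate} is trivial if $b$ has odd sum at a vertex. Otherwise it follows from Lemma \ref{lem:coh} and Proposition \ref{prop:reduction} with $p=\prod_e\ell_e^{b_e}$.

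\section{The growth rate}\label{sec:rate}

We prove item 2 of Theorem \ref{thm:rate} in Subsections \ref{sub:minmax} and \ref{sub:poly}, item 3 in Subsection \ref{sub:euclid}, and item 4 in Subsection \ref{sub:complex}.

\subsection{The minimax formula}\label{sub:minmax}

Minimax values such as \eqref{eq:rho} are familiar upper bounds in the saddle point method \cite{PW}. Here the bound is exact. The analytic continuation in the first step below follows Duistermaat and van der Kallen \cite{DK}.

\begin{proposition}\label{prop:minmax}
One has $\limsup_km_k^{1/k}=\rho\le1$.
\end{proposition}

\begin{proof}
Call the left-hand side $\rho'$. Taking $\gamma=K$ gives $\rho\le1$. Up to powers of $k$, Lemma \ref{lem:coh} expresses $m_k$ through integrals $\int_Kpf^{k-2}\mu$, where $p=\prod_e\ell_e^{2c_e-b_e}$ is regular on $X$. These may be computed, up to a fixed factor, on any cycle as in \eqref{eq:rho}. So $\rho'\le\rho$.

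For the converse, recall that $f:X\to\C$ is a locally trivial fibration outside a finite set $\Sigma\subset\C$ \cite[Corollaire 5.1]{Ve}. Let $R>\rho'$, and choose $r\in(\rho',R)$ so that the circle $|z|=r$ misses $\Sigma$.

{\bf First step.} There are a compact set $Q\subset X$ and a constant $C$ such that
\begin{equation}\label{eq:uniform}
\Big|\int_Kpf^k\mu\Big|\le Cr^k\sup_Q|p|
\end{equation}
for all $k\ge0$ and all holomorphic functions $p$ on $X$.

By density we may assume that $p$ is regular. By Proposition \ref{prop:reduction}, the series
$$I_p(z)=\sum_{k\ge0}z^{-k-1}\int_Kpf^k\mu$$
is holomorphic for $|z|>\rho'$. For $|z|>1$ it equals $\int_Kp\mu/(z-f)$.

Join $z_0=2$ to a point $z_1$ of the circle by a path $z_t$ in $\{|z|>\rho'\}\setminus\Sigma$. An isotopy of $\C$ supported in a small disc missing $\Sigma$ lifts to $X$. Composing such lifts, we get an isotopy $\Phi_t$ of $X$ carrying $f^{-1}(z_0)$ to $f^{-1}(z_t)$. The cycle $\Phi_t(K)$ misses $f^{-1}(z)$ for $z$ near $z_t$. Since the form $p\mu/(z-f)$ is closed, its periods on these cycles give the analytic continuation of $I_p$ along the path.

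Thus, near $z_1$, the function $I_p$ is an integral over a compact cycle, which we may take smooth and which does not depend on $p$. Finitely many such cycles suffice for the whole circle. Cauchy's formula now gives \eqref{eq:uniform}.

{\bf Second step.} The form $\mu$ has a non-zero period on $X_R=\{|f|<R\}$.

Suppose not. Since $X_R$ is Stein, $\mu=d\eta$ for a holomorphic form $\eta$ on $X_R$. Embed $X_R$ as the closed hypersurface $\{z=f\}$ of the Stein manifold $X\times\{|z|<R\}$, and extend the coefficients of $\eta$ in an invariant coframe. This gives a series $\sum\eta_kz^k$ of holomorphic forms on $X$, convergent for $|z|<R$, with $\eta=\sum f^k\eta_k$ on $X_R$. Hence
$$\mu-\sum_k\big(z^kd\eta_k+kz^{k-1}df\wedge\eta_k\big)=(z-f)\sum_kz^k\tau_k$$
for a convergent series of holomorphic $n$-forms $\tau_k$, because the left-hand side vanishes on $\{z=f\}$.

By \eqref{eq:uniform} and Cauchy's estimates, the functional $\sum z^k\alpha_k\mapsto\sum\int_Kf^k\alpha_k$ converges absolutely on all such series. On the right-hand side it telescopes to $0$. On the left-hand side it gives $1-\sum_k\int_Kd(f^k\eta_k)=1$. This is a contradiction.

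A cycle on which $\mu$ has a non-zero period is non-zero in $H_n(X;\Q)$. So $\rho\le R$, and $R>\rho'$ was arbitrary.
\end{proof}

\subsection{Polynomial bounds}\label{sub:poly}

If $\rho=0$, item 2 is proved. Suppose that $\rho>0$, and let $b\in\{0,2\}^E$ satisfy $\limsup_k|U(\Gamma,kc-b)|^{1/k}=\rho$.

The standard evaluations of $\Gamma$ are integers, and their generating series is rational \cite{We,GV}. By \cite{Li}, the sequence $a_k=\ev{\Gamma,kc-b}$ therefore satisfies a linear recurrence with polynomial coefficients. It is exponentially bounded, so $\sum a_kt^k$ is a $G$-function. The coefficients of a $G$-function with finite radius of convergence $1/R$ have an expansion of Nilsson type \cite{Ga,GV}, whose leading part reads
$$a_k=R^kk^{\nu}(\log k)^{\nu'}\Big(\sum_{j=1}^JA_j\lambda_j^k+o(1)\Big).$$
Here $J\ge1$, the $A_j$ are non-zero, and the $\lambda_j$ are distinct of modulus one.

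Applied to each such $b$, this gives $m_k\le k^C\rho^k$. By invertibility of the Vandermonde matrix, it also gives
$$\max_{0\le j<J}|U(\Gamma,(k+j)c-b)|\ge k^{-C}\rho^k$$
for all large $k$. By item 1, applied to the shifts $jc-b$, the left-hand side is at most $k^{C'}m_k$. This proves item 2.

\subsection{Euclidean configurations}\label{sub:euclid}

If there is no Euclidean configuration, Lemma \ref{lem:crit} gives $\rho\le\max_K|f|<1$.

Suppose that there is one. After a global rotation, it gives a critical point $g^0\in K$ of $f$ with $|f(g^0)|=1$. The regular function
$$p(g)=\prod_{v\ne v_0}\tfrac14\big(\tr\big((g^0_v)^{-1}g_v\big)\big)^2$$
maps $K$ to $[0,1]$. It equals $1$ only at $g^0$, and this maximum is non-degenerate. Fix an integer $q\ge1$. Then $pf^q$ is critical at $g^0$, and its modulus has a unique and non-degenerate maximum there. By Laplace's method \cite[Theorem 7.7.5]{Ho},
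$$\Big|\int_K(pf^q)^k\mu\Big|\sim\kappa_q\,k^{-n/2},\qquad\kappa_q>0.$$
Computing this integral on a cycle $\gamma$ as in \eqref{eq:rho}, we find $\max_\gamma|p|\cdot(\max_\gamma|f|)^q\ge1$. Letting $q\to\infty$ gives $\max_\gamma|f|\ge1$. So $\rho=1$, which proves item 3.

\subsection{Complex configurations}\label{sub:complex}

Consider the sets $W\subset H$ with at least two elements which are connected in $\Gamma'$ and contain at most one half-edge at $v_0$. For each of them put
$$w_W(c)=\sum_{e\subset W}c_e-\sum_{\alpha\subset W}c_\alpha .$$
This is a non-zero linear form in $c$. To see this, call a vertex of $\Gamma$ full if $W$ contains at least two of its half-edges. If no vertex is full, then $W$ is an edge $e$ and $w_W=c_e$. Otherwise, as $v_0$ is not full, some edge has exactly one full end, and its coefficient is not an integer. The hyperplanes in item 4 are the kernels of the $w_W$. We assume that $c$ lies on none of them and that $\rho>0$.

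\begin{lemma}
The number $\rho$ is the modulus of a critical value of $f$.
\end{lemma}

\begin{proof}
On $(\P^1)^n$, the function $f$ is a constant multiple of
$$\prod_{e=(h,\bar h)}[x_h,x_{\bar h}]^{c_e}\Big/\prod_{\alpha=\{h,h'\}}[x_h,x_{h'}]^{c_\alpha}.$$
The complement of $Y$ is locally a hyperplane arrangement. Each of its irreducible flats is the locus where the points indexed by one of the sets $W$ coincide. Blowing up these flats in order of increasing dimension gives a compactification $\bar Y$ whose boundary $D$ has normal crossings \cite{DP}. The order of $f$ along the component indexed by $W$ is $w_W(c)\ne0$. So $d\log f$, as a section of $\Omega^1(\log D)$, has no zero on $D$.

Suppose that $f$ has no critical point in a band $\rho e^{-\epsilon}\le|f|\le\rho e^{\epsilon}$. A partition of unity gives a smooth section $\xi$ of $T\bar Y(-\log D)$ such that $d\log f(\xi)$ lies in $[-1,0]$ everywhere and equals $-1$ on the band. Its flow on $Y$ is complete, because $\xi$ is tangent to $D$. Multiply $\xi$ by a function of $|f|$ with values in $[0,1]$, which equals $1$ on the band and vanishes near $0$. We obtain a complete flow on $X$ which pushes $\{|f|<\rho e^\epsilon\}$ into $\{|f|\le\rho e^{-\epsilon}\}$. This contradicts \eqref{eq:rho}. As $f$ has finitely many critical values, the lemma follows.
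\end{proof}

Let $g\in Y$ be critical. By \eqref{eq:dlog}, the involutions $\Pi_h$ satisfy $\sum c_h\Pi_h=0$ at each $v\ne v_0$. Since $\Pi_{\bar h}=-\Pi_h$, this also holds at $v_0$. So they form a complex configuration.

Let $v=v(h)$. Both $\Pi_h$ and $g_vP(u_h)g_v^{-1}$ are traceless and fix $x_h$, so their difference is nilpotent and kills $x_h$. Non-zero nilpotent matrices with three distinct kernels are linearly independent, and both triples at $v$ satisfy the same linear relation. Hence $\Pi_h=g_vP(u_h)g_v^{-1}$.

Let $u^\perp$ be the unit vector orthogonal to $u$ with $[u,u^\perp]=1$. Comparing eigenlines along $e=(h,\bar h)$, we get
$$g_{v(\bar h)}u_{\bar h}=\ell_e\,g_{v(h)}u_h^\perp,\qquad g_{v(\bar h)}u_{\bar h}^\perp=-\ell_e^{-1}g_{v(h)}u_h .$$
Thus the frames of the two triangles differ by the rotation $\mathrm{diag}(\ell_e^{-1},\ell_e)$ about their common edge. The angle of this rotation is the dihedral angle $\theta_e$, up to a real constant depending on the phases of $u_h$ and $u_{\bar h}$. So $|\ell_e|=e^{\pm\mathrm{Im}\,\theta_e/2}$, with one sign for all edges, fixed by the orientation convention. Hence $|f(g)|=e^{\pm\mathrm{Im}\,S}$. Since $\rho\le1$, item 4 follows, and Theorem \ref{thm:rate} is proved.

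\section{The uniform coloring}\label{sec:exist}

From now on $c=2$ on every edge. We prove the following statement in Subsections \ref{sub:vertex} and \ref{sub:glue}, and then deduce Theorems \ref{thm:main} and \ref{thm:hol}.

\begin{proposition}\label{prop:exist}
For every holonomy $\psi$, the network $(\Gamma,2,\psi)$ has a Euclidean configuration.
\end{proposition}

We obtain configurations as intersection points of two Lagrangians which cannot be displaced from each other. Idel and Wolf \cite{IW} used this principle to scale unitary matrices. The facts (F1)--(F3) from Floer theory are stated in Appendix \ref{app:floer}.

\subsection{The Lagrangian of a vertex}\label{sub:vertex}

In a product of spheres of equal areas, let $\sigma_i$ be the homology class of the $i$-th factor, and let $(a_i)$ be the dual basis of $H^2$. The set
$$L_0=\{P_1+P_2+P_3=0\}\subset M_0=(S^2)^3$$
is a Lagrangian copy of $\SO_3$. We fix a spin structure on it. Smith \cite{Sm} proved that $L_0$ is non-displaceable, using its symmetries and a $B$-field. The next lemma applies his method to find all the $B$-fields we need.

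\begin{lemma}\label{lem:vertex}
Let $\phi_1,\phi_2,\phi_3\in\C^*$ have sum zero. There is a $B$-field $\chi$ on $(M_0,L_0)$ such that $\chi(\sigma_i)=\phi_i^{-2}$, $HF(L_0;\chi)\ne0$ and $\CO(a_i)=T/\phi_i$.
\end{lemma}

\begin{proof}
Below, $\{i,j,k\}=\{1,2,3\}$. The divisor $D_i=\{P_j=P_k\}$ is dual to $a_j+a_k$. The complement of the three divisors is $\PSL_2(\C)$, which retracts onto $L_0$. So $H_2(M_0,L_0)$ has a basis $(\beta_i)$ dual to $(D_i)$, and $\sigma_i=\beta_j+\beta_k$. It follows that each $\beta_i$ has Maslov index $2$ and half the area of a sphere. In particular $L_0$ is monotone. A $B$-field is a point $y\in(\C^*)^3$, where $y_i=\chi(\beta_i)$.

As $L_0$ is a rational homology sphere, its pearl complex over $\C[y_1^{\pm1},y_2^{\pm1},y_3^{\pm1}]$ reduces to two generators, of degrees $0$ and $3$. The differential is multiplication by a Laurent polynomial $\delta$, homogeneous of degree $2$. So $HF(L_0;\chi)\ne0$ exactly when $\delta(y)=0$.

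The cyclic permutation of the factors has order three, so it preserves the orientation and the spin structure of $L_0$. By (F1), $\delta$ is invariant under cyclic permutations of the $y_i$. No monomial of degree $2$ has this property. Hence the zero set $Z$ of $\delta$ in $(\C^*)^3$ is non-empty, of dimension at least two.

By positivity of intersections, a holomorphic disc of Maslov index $2$ lies in one of the classes $\beta_i$. By (F2) and symmetry, $\CO(a_j+a_k)=\nu y_iT$ for an integer $\nu$ independent of $i$. Thus
$$\CO(a_i)=\tfrac\nu2\,(y_j+y_k-y_i)\,T.$$
In quantum cohomology $a_i^2=y_jy_kT^2$, and $\CO$ is a unital ring homomorphism. So the three quadratic forms
$$q_i=\nu^2(y_j+y_k-y_i)^2-4y_jy_k$$
vanish on $Z$. This forces $\nu\ne0$, so each $q_i$ has rank three and is irreducible. As $\dim Z\ge2$, the $q_i$ are proportional, and $Z$ is their whole zero set in $(\C^*)^3$. They have the same coefficient of $y_1^2$, so they are equal. Comparing the coefficients of $y_jy_k$ in $q_i$ and $q_j$ gives $2\nu^2-4=-2\nu^2$, that is, $\nu^2=1$.

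Now take $y_i=-\nu\phi_i^2/(\phi_1\phi_2\phi_3)$. Then $y_jy_k=\phi_i^{-2}$. Since $\phi_i^2=(\phi_j+\phi_k)^2$, we also have $\frac\nu2(y_j+y_k-y_i)=1/\phi_i$. So $q_i(y)=0$, hence $y\in Z$, and $y$ has all the required properties.
\end{proof}

\subsection{Gluing along a flow}\label{sub:glue}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Every edge of $\Gamma$ lies on a cycle. A generic complex combination of oriented cycles therefore gives numbers $\phi_h\in\C^*$ with
$$\phi_{\bar h}=-\phi_h,\qquad\sum_{v(h)=v}\phi_h=0.$$

Let $M=(S^2)^H$, with the character $\chi(\sigma_h)=\phi_h^{-2}$. Its quantum cohomology is generated by the $a_h$, with the relations $a_h^2=T^2/\phi_h^2$. It is a product of copies of the Novikov field, with idempotents
$$\pi_\epsilon=\prod_h\tfrac12\big(1+\epsilon_h\phi_hT^{-1}a_h\big),\qquad\epsilon\in\{\pm1\}^H.$$
We have $a_h\pi_\epsilon=(\epsilon_hT/\phi_h)\pi_\epsilon$. Let $\pi_+$ be the idempotent with all signs positive. Consider the monotone Lagrangians
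$$L_V=\prod_{v\in V}L_0,\qquad L_E=\prod_{e=(h,\bar h)}\{P_h+P_{\bar h}=0\}.$$

By Lemma \ref{lem:vertex} and the K\"unneth formula, $\chi$ extends to a $B$-field on $(M,L_V)$ with $HF(L_V)\ne0$ and $\CO(a_h)=T/\phi_h$. Hence $\CO(\pi_+)=1\ne0$ for $L_V$.

The Lagrangian $L_E$ is a product of antidiagonal spheres; for a single factor, compare \cite{ElP}. Since $\chi(\sigma_h)=\chi(\sigma_{\bar h})$, the character $\chi$ descends to $H_2(M,L_E)$. There is a Morse function on $L_E$ with only even indices, so $HF(L_E)\ne0$. Hence $\CO(\pi_\epsilon)\ne0$ for some $\epsilon$.

The diagonal $\{P_h=P_{\bar h}\}$ misses $L_E$, and the minimal Maslov number of $L_E$ is $4$. So (F2) gives $\CO(a_h+a_{\bar h})=0$, which forces $\epsilon_h=\epsilon_{\bar h}$. Exchanging the factors $h$ and $\bar h$ preserves $L_E$, its unique spin structure and $\chi$. It acts on $\pi_\epsilon$ by reversing both $\epsilon_h$ and $\epsilon_{\bar h}$. Applying such exchanges, we get $\CO(\pi_+)\ne0$ for $L_E$ as well.

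By (F3), $L_V$ meets every image of $L_E$ under a Hamiltonian diffeomorphism. Take the diffeomorphism which, for each edge $e=(h,\bar h)$, rotates the factor $h$ by $\psi_h$. An intersection point is then a Euclidean configuration of $(\Gamma,2,\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:exist} and Theorem \ref{thm:rate}, $\rho=1$ and $m_{k+1}=k^{O(1)}$. The maximum defining $m_{k+1}$ runs over all colorings with values in $\{2k,2k+2\}$. It remains to apply \eqref{eq:norm}.
\end{proof}

\subsection{Generic holonomies}

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Consider the map
$$\Psi:\SO_3^V\times G^E\to(S^2\times S^2)^E,\qquad(g,\psi)\mapsto\big(P(x_h),\ \psi_h\cdot P(x_{\bar h})\big)_{e=(h,\bar h)}.$$
Varying $\psi$ shows that $\Psi$ is transverse to $L_E$. So $\mathcal Z=\Psi^{-1}(L_E)$ is a compact manifold of dimension $9N=\dim G^E$. By Proposition \ref{prop:exist}, the projection $\mathcal Z\to G^E$ is onto. By Sard's theorem, its regular values form an open set of full measure, over which it is a finite covering.

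Let $\psi$ be a regular value, with fiber $g^1,\dots,g^J$, where $J\ge1$. Then $\Psi(\cdot,\psi)$ is transverse to $L_E$, whose codimension is $6N=\dim\SO_3^V$. By \eqref{eq:bracket} and Lemma \ref{lem:crit}, the $g^j$ are the global maxima of $|f_\psi|$, they are non-degenerate, and they are critical for $f_\psi$. Laplace's method and Lemma \ref{lem:coh} give
\begin{equation}\label{eq:generic}
|U(\Gamma,2k,\psi)|=k^{-3N/2}\Big(\Big|\sum_{j=1}^JA_j\lambda_j^k\Big|+o(1)\Big),
\end{equation}
where $A_j\ne0$ and $\lambda_j=f_\psi(g^j)\in S^1$.

Locally, the $g^j$ depend smoothly on $\psi$. As $g^j$ is critical, the derivative of $\log\lambda_j$ along $\psi_h\mapsto e^{t\xi}\psi_h$, for $e=(h,\bar h)$, is $-\tr(\xi P(x_h))$. So $d\log\lambda_j$ determines the configuration, and hence $g^j$. For $i\ne j$, the ratio $\lambda_i/\lambda_j$ is therefore a submersion to $S^1$, and it equals $1$ at most on a hypersurface.

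Thus the $\lambda_j$ are distinct on an open set of full measure. There the sum in \eqref{eq:generic} does not tend to zero, and \eqref{eq:norm} concludes.
\end{proof}

\appendix
\section{Floer cohomology with $B$-fields}\label{app:floer}

We refer to \cite{BC,Sm} for the constructions. Let $M$ be a product of spheres of equal areas, and let $L\subset M$ be a closed connected monotone Lagrangian which is oriented and spin. A \emph{$B$-field} is a character $\chi:H_2(M,L;\Z)\to\C^*$. We work over the complex Novikov field in a variable $T$, and give a curve of class $\beta$ and Maslov index $2m$ the weight $\chi(\beta)T^m$.

One obtains the quantum cohomology ring $QH(M;\chi)$, which depends only on the character induced on $H_2(M)$, the Floer cohomology ring $HF(L;\chi)$, and a unital ring homomorphism
$$\CO:QH(M;\chi)\to HF(L;\chi).$$
We use the following properties.

\begin{itemize}
\item[(F1)] Floer cohomology is computed by the pearl complex. This is a graded deformation of the Morse complex of $L$ by terms of positive Maslov index, defined over the group ring $\C[H_2(M,L)]$. The ring $HF$ and the map $\CO$ satisfy the K\"unneth formula and are natural under symplectomorphisms. A symplectomorphism preserving $L$ and its spin structure acts on $H^*(L)\otimes\C[H_2(M,L)]$, and this action commutes with the differentials of the associated spectral sequence \cite[Theorem 4]{Sm}.

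\item[(F2)] Let $D\subset M$ be a complex hypersurface disjoint from $L$, with dual class $[D]$. Then
$$\CO[D]=\sum_\beta\nu_\beta\,(\beta\cdot D)\,\chi(\beta)\,T,$$
where $\beta$ runs over the classes of Maslov index $2$, and $\nu_\beta\in\Z$ counts the discs of class $\beta$ through a generic point of $L$. See \cite[\S6]{Au}, and \cite[Theorem 3]{Sm} for homogeneous Lagrangians such as ours.

\item[(F3)] Let $L,L'$ carry $B$-fields inducing the same character of $H_2(M)$, and let $\pi$ be the unit of a field factor of $QH(M;\chi)$. If $\CO(\pi)\ne0$ for both $L$ and $L'$, then $L$ meets every Hamiltonian image of $L'$.

Indeed, both Lagrangians are heavy and superheavy for the quasi-state of $\pi$. This is \cite[Theorem 1.6]{FOOO}, proved in Part 4 of that memoir in a form that includes $B$-fields. These properties are invariant under Hamiltonian diffeomorphisms, and a heavy set meets every superheavy set \cite[Theorem 1.4]{EP}.
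\end{itemize}

\begin{thebibliography}{99}

\bibitem{Ab} A. Abdesselam, \emph{On the volume conjecture for classical spin networks}, J. Knot Theory Ramifications 21 (2012); arXiv:0904.1734.

\bibitem{Au} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem{BC} P. Biran and O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009); arXiv:0808.2440.

\bibitem{BD} F. Brown and C. Dupont, \emph{Single-valued integration and superstring amplitudes in genus zero}, arXiv:1910.01107.

\bibitem{CCR} M. Chmutov, S. Chmutov and Y. Rong, \emph{Knight move in chromatic cohomology}, European J. Combin. 29 (2008).

\bibitem{CM} F. Costantino and J. March\'e, \emph{Generating series and asymptotics of classical spin networks}, arXiv:1103.5644.

\bibitem{DP} C. De Concini and C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).

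\bibitem{D1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{D2} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DGH} R. Dowdall, H. Gomes and F. Hellmann, \emph{Asymptotic analysis of the Ponzano--Regge model for handlebodies}, arXiv:0909.2027.

\bibitem{DK} J. J. Duistermaat and W. van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998).

\bibitem{EH} M. Eastwood and S. Huggett, \emph{Euler characteristics and chromatic polynomials}, European J. Combin. 28 (2007).

\bibitem{ElP} Y. Eliashberg and L. Polterovich, \emph{Symplectic quasi-states on the quadric surface and Lagrangian submanifolds}, preprint, 2010.

\bibitem{EP} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009); arXiv:0704.0105.

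\bibitem{ESV} H. Esnault, V. Schechtman and E. Viehweg, \emph{Cohomology of local systems on the complement of hyperplanes}, Invent. Math. 109 (1992).

\bibitem{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. 260 (2019); arXiv:1105.5123.

\bibitem{Ga} S. Garoufalidis, \emph{$G$-functions and multisum versus holonomic sequences}, Adv. Math. 220 (2009).

\bibitem{GV} S. Garoufalidis and R. van der Veen, \emph{Asymptotics of classical spin networks}, with an appendix by D. Zagier, Geom. Topol. 17 (2013); arXiv:0902.3113.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{HMM} H. Houdrouge, B. Miraftab and P. Morin, \emph{2-dimensional unit vector flows}, arXiv:2602.21526.

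\bibitem{IW} M. Idel and M. Wolf, \emph{Sinkhorn normal form for unitary matrices}, Linear Algebra Appl. 471 (2015).

\bibitem{Ja} K. Jain, \emph{Unit vector flows}, Open Problem Garden, 2007.

\bibitem{Li} L. Lipshitz, \emph{The diagonal of a D-finite power series is D-finite}, J. Algebra 113 (1988).

\bibitem{LS} E. Livine and S. Speziale, \emph{A new spinfoam vertex for quantum gravity}, Phys. Rev. D 76 (2007).

\bibitem{PW} R. Pemantle and M. Wilson, \emph{Analytic combinatorics in several variables}, Cambridge University Press, 2013.

\bibitem{PR} G. Ponzano and T. Regge, \emph{Semiclassical limit of Racah coefficients}, in Spectroscopic and group theoretical methods in physics, North-Holland, 1968.

\bibitem{Ro} J. Roberts, \emph{Classical $6j$-symbols and the tetrahedron}, Geom. Topol. 3 (1999).

\bibitem{Sm} J. Smith, \emph{Discrete and continuous symmetries in monotone Floer theory}, Selecta Math. 26 (2020); arXiv:1703.05343.

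\bibitem{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem{We} B. Westbury, \emph{A generating function for spin network evaluations}, Banach Center Publ. 42 (1998).

\end{thebibliography}

\end{document}
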